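\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{coro}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\spec}{Spec}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\eps{\varepsilon}

\begin{document}

\title{On the proportion of numerical semigroups which are not Weierstrass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a positive proportion of all numerical semigroups, we determine every
deformation of the associated monomial curve and find that none is smooth. It
follows that a positive proportion of the numerical semigroups of genus $g$ are
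not Weierstrass semigroups.
\end{abstract}

\maketitle

\section{Introduction}

A numerical semigroup of genus $g$ is a submonoid $S\subset\ZZ_{\geq0}$ whose
complement, the set of gaps, has $g$ elements. It is called Weierstrass if it is
the set of pole orders at a point $p$ of a compact Riemann surface $C$ of the
meromorphic functions which are holomorphic on $C\setminus\{p\}$. Hurwitz
\cite{hurwitz} asked in 1893 whether every numerical semigroup is Weierstrass.
There are exceptions, but it has remained unclear whether they form more than a
vanishing fraction of all semigroups.

Large families of Weierstrass semigroups were constructed by Eisenbud-Harris
\cite{eh} and Pflueger \cite{pflueger}. The first non-Weierstrass semigroup, of
genus $16$, is due to Buchweitz \cite{buch1}, who counted pluricanonical
differentials. Symmetric examples were obtained from double covers by St\"ohr
and Torres \cite{torres}, and Eisenbud and Schreyer \cite{es} recently found an
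obstruction coming from syzygies. Komeda \cite{komeda} raised the question of how
often Buchweitz's obstruction applies. Kaplan and Ye \cite{ky} proved that the
semigroups excluded by Buchweitz and those realized by Eisenbud and Harris both
have density zero, and they left open the density of the Weierstrass semigroups.
To our knowledge, no obstruction has been shown to apply with positive density,
so that even the value $1$ was possible. We rule out this value by studying the
monomial curve $Y_S=\spec\CC[t^n:n\in S]$. Let $n_g$ denote the number of
numerical semigroups of genus $g$.

\begin{main}
\label{thmA}
There exists $c>0$ such that, for all large $g$, at least $c\,n_g$ numerical
semigroups $S$ of genus $g$ have the following property: the semiuniversal
deformation of $(Y_S,0)$ has a smooth base, and all of its fibers are singular.
\end{main}

By a theorem of Pinkham \cite{pink}, the monomial curve of a Weierstrass
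semigroup is smoothable. We therefore obtain:

\begin{coro}
\label{corB}
If $w_g$ denotes the number of Weierstrass semigroups of genus $g$, then
$$
\limsup_{g\to\infty}\frac{w_g}{n_g}<1.
$$
\end{coro}

\begin{rmk}
It is natural to expect that $w_g/n_g\to0$. We do not prove this.
Remark \ref{limits} explains where our method stops.
\end{rmk}

The plan of the proof is taken from the classification of ALE K\"ahler manifolds
by Hein, R\u asdeaconu and \c Suvaina \cite{hrs}. They use the section ring of a
divisor at infinity to degenerate an open manifold to a cone, following
\cite{pink}, and then apply a rigidity theorem for the cone, due to Schlessinger.
In our case the divisor is the point $p$ and the cone is $Y_S$. The rigidity
theorem has to be supplied, and this is the new part of the paper. The curve
$Y_S$ has many deformations, but we show that for a sufficiently random $S$ they
all belong to one explicit family of singular rational curves.

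Families of this kind were used by Mumford \cite{mumford}, Pinkham \cite{pink}
and Greuel \cite{greuel} to show that certain \emph{general} curve singularities
are not smoothable. Those results do not decide the question for the monomial
curves, which are the most special members of the families. Identifying a
component of a deformation space by computing a tangent space is the method of
Iarrobino and Emsalem \cite{ie}.

A semigroup is symmetric if its largest gap is $2g-1$, or equivalently if $Y_S$
is Gorenstein. Non-smoothable Gorenstein curves with many branches were found by
Stevens \cite{stevens}. Our argument also produces monomial ones.

\begin{main}
\label{thmC}
There exists $c>0$ such that, for all large $g$ divisible by $3$, at least
$c\,2^{g/3}$ symmetric semigroups of genus $g$ have the property in Theorem
\ref{thmA}. In particular, their monomial curves are Gorenstein and not
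smoothable.
\end{main}

\begin{rmk}
By Backelin \cite{backelin}, there are $O(2^{g/3})$ symmetric semigroups of genus
$g$. Thus Theorem \ref{thmC} also concerns a positive proportion.
\end{rmk}

\section{First order deformations of monomial curves}

Throughout the paper, intervals are understood to be intervals of integers.

\subsection{Two classes of semigroups}

Fix an integer $m\geq2$ and a partition $[0,m)=A\sqcup B$ with $0,1\in A$. The set
$$
S_2(A)=\{0\}\cup(m+A)\cup[2m,\infty)
$$
is a numerical semigroup of genus $m-1+|B|$. We call $A$ self-dual if
$i\mapsto m-1-i$ exchanges $A$ and $B$. In that case $m-1\notin A+A$, and so
$$
S_3(A)=S_2(A)\setminus\{3m-1\}
$$
is also a numerical semigroup. It is symmetric, of genus $3m/2$. We treat the two
cases together, writing $S=S_q(A)$ with $q\in\{2,3\}$ and
$$
e(n)=\min\{q,\lfloor n/m\rfloor\},\qquad n\in S.
$$

For $k\in\ZZ$, let $N_k=\{n\in S:n-k\notin S\}$. We will often use the following
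property:
\begin{equation}
\label{hered}
a,b\in S\ \text{ and }\ a+b\in N_k\quad\Longrightarrow\quad a,b\in N_k.
\end{equation}

\begin{defn}
Let $k\in\ZZ$.
\begin{itemize}
\item[i)] A $k$-cocycle is a function $c:N_k\to\CC$ such that $c(a+b)=c(a)+c(b)$
whenever $a,b\in S$ and $a+b\in N_k$.
\item[ii)] An element $n\in N_k$ is low if $n-k<e(n)m$. Low elements exist only
for $k\geq1$.
\item[iii)] The semigroup $S$ is stiff if, for every $k\geq1$ and every
$k$-cocycle $c$, there exist $\alpha,\beta\in\CC$, with $\alpha=0$ when $k>m$,
such that
$$
c(n)=\beta n+\alpha e(n)\quad\text{for all low }n\in N_k.
$$
\end{itemize}
\end{defn}

Cocycles describe the graded pieces of $T^1$ of a monomial curve; compare
\cite{pink,buch2}. We prove the statement that we need. Write $\CC[S]$ for the
coordinate ring of $Y_S$, and let $\eps^2=0$.

\begin{lemma}
\label{normalform}
Suppose that $S$ is stiff. Then every flat deformation of $\CC[S]$ over
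$\CC[\eps]$ is isomorphic to a subring of $\CC[\eps][t]$ with a
$\CC[\eps]$-basis
$$
f_n=h^{e(n)}\,t^{\,n-e(n)m}+\eps g_n,\qquad n\in S.
$$
Here $h\equiv t^m \pmod\eps$ is a monic polynomial of degree $m$, $g_0=0$, and
$g_n$ is a linear combination of monomials $t^j$ with $j\notin S$ and
$j\geq e(n)m$.
\end{lemma}

\begin{proof}
Let $R$ be such a deformation. A lift of $t^m$ is not a zero divisor in $R$.
Inverting it gives a deformation of the smooth algebra $\CC[t^{\pm1}]$, which is
trivial. Hence $R$ embeds in $\CC[\eps][t^{\pm1}]$, and it has a basis
$$
f_n=t^n+\eps\sum_kc_k(n)\,t^{n-k},\qquad n\in S,
$$
with $f_0=1$. The elements of $R$ which vanish modulo $\eps$ are those of
$\eps\CC[S]$. Since
$$
f_af_b-f_{a+b}=\eps\sum_k\big(c_k(a)+c_k(b)-c_k(a+b)\big)\,t^{a+b-k}
$$
lies in $R$, the restriction of $c_k$ to $N_k$ is a $k$-cocycle. By
(\ref{hered}), a cocycle is determined by its values on the generators of $S$
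which lie in $N_k$. So only finitely many of these cocycles are nonzero.

For $k\geq1$ let $\alpha_k,\beta_k$ be the constants provided by stiffness, taken
to be zero if the cocycle is zero. The automorphism
$t\mapsto t-\eps\sum\beta_kt^{1-k}$ subtracts $\beta_kn$ from $c_k(n)$, so we may
assume that all $\beta_k$ vanish. Put $h=t^m+\eps\sum_{k=1}^m\alpha_kt^{m-k}$.
Then
$$
h^{e(n)}\,t^{\,n-e(n)m}=t^n+\eps\,e(n)\sum_{k=1}^m\alpha_kt^{n-k}.
$$
The difference between $f_n$ and this element involves only terms $\eps t^j$ with
$j\in S$ or $j\geq e(n)m$. The terms with $j\in S$ belong to $R$ and can be
subtracted from $f_n$.
\end{proof}

\subsection{A criterion for stiffness}
\label{criterion}

Let $\ell\geq42$ and $m\geq1000\,\ell$. We say that $A$ has $\ell$-sharp ends if
$$
[0,\ell)\subset A\quad\text{and}\quad[m-\ell,m)\subset B.
$$
For $k\geq1$ we put $\kappa=\min\{k,m\}$ and
\begin{gather*}
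A_k=\{i\in A:\ i<k,\ i\neq k-m\},\qquad A_k'=A_k\cap[0,2\kappa/3],\\
\Gamma_k=\{s\in[0,k):\ 2m+s\in N_k\}.
\end{gather*}
The low elements of $N_k$ in $[m,2m)$ are exactly the numbers $m+i$ with
$i\in A_k$. By (\ref{hered}), if $i,j\in A$ and $i+j\in\Gamma_k$, then
$i,j\in A_k$.

We consider seven conditions. The first two do not involve $k$.
\begin{itemize}
\item[(1)] Every $d\in[0,m)$ with $2m+d\in S$ belongs to $A+A$.
\item[(2)] For every $d\in[0,m/3]$ there is $u\in A\cap[0,d]$ with
$m-1-d+u\in B$.
\end{itemize}
The next three are required for every $k>\ell$.
\begin{itemize}
\item[(3)] If $i,j,i',j'\in A_k'$ and $i-j=i'-j'\geq0$, there is an integer $s$
with $s-i,\ s-i'\in A$ and $s,\ s-i+j\in\Gamma_k$.
\item[(4)] For every $\delta\in[1,\kappa/2]$ there is $i\in[0,\kappa/7]$ with
$i,\ i+\delta,\ i+\delta+1\in A_k'$.
\item[(5)] Every $s\in[2\kappa/3,5\kappa/4]$ with $2m+s\in S$ belongs to
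$A_k'+A_k'$.
\end{itemize}
The last two are required for every $k>m$.
\begin{itemize}
\item[(6)] For every $i\in A_k$ with $i>2m/3$ there is $u\in A\cap[0,m/4]$ with
$i+u\in\Gamma_k$.
\item[(7)] The set $\Gamma_k$ meets $[m,5m/4]$.
\end{itemize}

\begin{prop}
\label{stiff}
If $A$ has $\ell$-sharp ends and satisfies {\rm(1)--(7)}, then $S$ is stiff.
\end{prop}

\begin{proof}
Let $c$ be a $k$-cocycle with $k\geq1$. Put $x(i)=c(m+i)$ for $i\in A_k$, and
$z(s)=c(2m+s)$ for $s\in\Gamma_k$. Then
\begin{equation}
\label{add}
x(i)+x(j)=z(i+j)\qquad\text{whenever }i,j\in A\text{ and }i+j\in\Gamma_k.
\end{equation}
We first prove that $x$ is the restriction of an affine function.

If $k\leq\ell$, then $A_k=\Gamma_k=[0,k)$ because the ends are sharp. Thus
$x(i)+x(0)=x(i-1)+x(1)$ for $2\leq i<k$, and $x$ is affine.

Suppose that $k>\ell$. For $i,j,i',j'$ and $s$ as in (3), four applications of
(\ref{add}) give
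$$
x(i)-x(j)=z(s)-z(s-i+j)=x(i')-x(j').
$$
Hence there is a function $D$ such that $x(i)-x(j)=D(i-j)$ for all $i\geq j$ in
$A_k'$. By (4), $D(\delta+1)=D(\delta)+D(1)$ for $1\leq\delta\leq\kappa/2$. So
$D(\delta)=\beta\delta$ for $\delta\leq\kappa/2$, where $\beta=D(1)$. Condition
(4) with $\delta=\lfloor\kappa/4\rfloor$ also provides an element of $A_k'$ in
$[\kappa/6,\kappa/2]$, and every element of $A_k'$ is within $\kappa/2$ of it.
Therefore $x(i)=\alpha'+\beta i$ on $A_k'$ for some constant $\alpha'$. By (5)
and (\ref{add}),
\begin{equation}
\label{zaffine}
z(s)=2\alpha'+\beta s\qquad\text{for }s\in\Gamma_k\cap[2\kappa/3,5\kappa/4].
\end{equation}
Now let $i\in A_k$ with $i>2\kappa/3$. There is $u\in A\cap[0,\kappa/3]$ such
that $i+u\in\Gamma_k$ and $i+u\leq5\kappa/4$. For $k>m$ this follows from (6).
For $k\leq m$ we apply (2) with $d=k-1-i$ and observe that
\begin{equation}
\label{depth}
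2m+(i+u)-k=m+(m-1-d+u)\in m+B.
\end{equation}
In both cases $u\in A_k'$. Then (\ref{add}) and (\ref{zaffine}) give
$x(i)=\alpha'+\beta i$, as required.

We have shown that for every $k\geq1$ there are constants $\alpha,\beta$ with
$c(n)=\beta n+\alpha$ for all low $n\in[m,2m)$. Also $c(0)=0$. It remains to
treat the elements $n\geq2m$.

Assume that $k\leq m$, and let $n\geq2m$ be low. If $n<3m$, then $n=2m+s$ with
$s\in\Gamma_k$. By (1) and (\ref{add}) we get $c(n)=\beta n+2\alpha$. If
$n\geq3m$, then $n-k$ is a gap which is at least $2m$. This forces $q=3$ and
$n=3m-1+k$. Write $n=m+(2m+k-1)$ if $k<m$, and $n=(m+1)+(3m-2)$ if $k=m$. Both
summands lie in $N_k$ and are low, so $c(n)=\beta n+3\alpha$. This is the
required formula.

Assume finally that $k>m$. Now every element of $N_k\cap[m,2m)$ is low. By (7),
choose $s\in\Gamma_k\cap[m,5m/4]$, and let $n=2m+s$. By (5), $n$ is a sum of two
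elements of $m+A$. By (1) applied to $d=s-m$, it is also a sum of three. In view
of (\ref{hered}),
$$
\beta n+2\alpha=c(n)=\beta n+3\alpha,
$$
and so $\alpha=0$. The set $m+A$ generates $S$: the elements in $[2m,3m)$ are
covered by (1), and if $n\geq3m$ then $n-m$ or $n-m-1$ lies in $S$. Using
(\ref{hered}) again, we conclude that $c(n)=\beta n$ on all of $N_k$.
\end{proof}

\section{Degenerating to the monomial curve}

We now compare two families which contain $Y_S$. The first exists whenever $S$
is Weierstrass, and has smooth general fiber. The second has only singular
fibers, and is versal whenever $S$ is stiff.

\subsection{The ring of sections of a point}

The following result is due to Pinkham \cite{pink}. We recall its short proof.

\begin{prop}
\label{sweep}
If $S$ is a Weierstrass semigroup, then $Y_S$ is smoothable.
\end{prop}

\begin{proof}
Let $S$ be the semigroup of $(C,p)$. Consider the graded domain
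$$
R(C,p)=\bigoplus_{n\geq0}H^0(C,\OO_C(np)),
$$
and let $\sigma$ be the constant function $1$, placed in degree one. Taking
leading coefficients in a local parameter at $p$ identifies $R(C,p)/(\sigma)$
with $\CC[S]$. In particular, $R(C,p)$ is finitely generated. It is torsion free,
hence flat, over $\CC[\sigma]$. For $a\neq0$, the quotient $R(C,p)/(\sigma-a)$ is
the coordinate ring of the smooth curve $C\setminus\{p\}$. Thus
$\sigma:\spec R(C,p)\to\CC$ is a smoothing of $Y_S$.
\end{proof}

\subsection{A versal family of singular curves}

Let $S=S_q(A)$. We introduce parameters $h_j$ and $\gamma_{ij}$, and set
$$
h=t^m+\sum_{j=0}^{m-1}h_jt^j,\qquad
v_i=t^i+\sum_{j\in B}\gamma_{ij}t^j\quad(i\in A).
$$

If $q=2$, let $T$ be the affine space with these coordinates, and let $\Lambda$
be its coordinate ring. We define
$$
\RR=\Lambda\oplus\bigoplus_{i\in A}\Lambda\,hv_i\oplus h^2\Lambda[t].
$$
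This is a subring of $\Lambda[t]$.

If $q=3$, we introduce further parameters $\lambda_0,\dots,\lambda_{m-2}$ and
$\mu_i$, $i\in A$. Let $\lambda$ be the linear functional on polynomials in $t$
which vanishes on the multiples of $h$, and satisfies $\lambda(t^{m-1})=1$ and
$\lambda(t^s)=\lambda_s$ for $s\leq m-2$. Let $T$ be the subscheme of the
parameter space defined by
\begin{equation}
\label{isotropy}
\lambda(v_iv_j)=0,\qquad i,j\in A,\ i\leq j.
\end{equation}
It contains the origin because $m-1\notin A+A$. The linear part of the equation
indexed by $(i,j)$ involves the parameters $\gamma$ only through
$\gamma_{j,m-1-i}+\gamma_{i,m-1-j}$. These linear forms are independent, so $T$
is smooth at the origin. With $\Lambda$ the coordinate ring of $T$, we define
$$
\RR=\Lambda\oplus\bigoplus_{i\in A}\Lambda\,(hv_i+\mu_ih^2t^{m-1})
\oplus h^2\ker\lambda.
$$
Here $\ker\lambda\subset\Lambda[t]$ has the basis consisting of
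$t^s-\lambda_st^{m-1}$, $s\leq m-2$, and $ht^s$, $s\geq0$. By (\ref{isotropy}),
$\RR$ is again a subring of $\Lambda[t]$.

In both cases $\RR$ is a free $\Lambda$-module and a direct summand of
$\Lambda[t]$. It is a finitely generated $\Lambda$-algebra, since it contains
$\Lambda[h^3]$, over which $\Lambda[t]$ is finite. Thus $\spec\RR\to T$ is a flat
family of curves, with fiber $Y_S$ over the origin.

\begin{thm}
\label{versal}
If $S$ is stiff, then $\spec\RR\to T$ is a versal deformation of $(Y_S,0)$. The
base of the semiuniversal deformation is smooth, and each of its fibers has a
point of embedding dimension at least $|A|\geq2$.
\end{thm}

\begin{proof}
The origin is the only singular point of the affine curve $Y_S$, so $Y_S$ and the
germ $(Y_S,0)$ have the same space $T^1$ of first order deformations. Let $R$ be
one of them, in the form given by Lemma \ref{normalform}. Note that $\eps h=\eps t^m$.

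If $q=2$, then $g_n=0$ for $n\geq2m$, while $g_{m+i}$ is a combination of the
monomials $t^{m+j}$ with $j\in B$. Hence $R$ is obtained from $\RR$ by giving the
parameters values in $\eps\CC$.

If $q=3$, then $g_n=0$ for $n\geq3m$, and $g_n$ is a multiple of $t^{3m-1}$ for
$2m\leq n<3m$. Moreover, $g_{m+i}$ is a combination of $t^{3m-1}$ and the
monomials $t^{m+j}$ with $j\in B$. These coefficients determine values of
$\lambda_s,\mu_i,\gamma_{ij}$ in $\eps\CC$. The product $f_{m+i}f_{m+j}$ is
congruent to $h^2v_iv_j$ modulo $h^3$, and it lies in
$R\cap h^2\CC[\eps][t]=h^2\ker\lambda$. Therefore (\ref{isotropy}) holds, and $R$
is again obtained from $\RR$.

So the Kodaira-Spencer map of our family is surjective. Let
$(\mathcal B,0)\subset(T^1,0)$ be the base of the semiuniversal deformation,
which exists by \cite{grauert}, and let $\psi:(T,0)\to(\mathcal B,0)$ induce our
family. Since $T$ is smooth at the origin, the composition $(T,0)\to(T^1,0)$ is a
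submersion. It follows that $(\mathcal B,0)=(T^1,0)$ and that $\psi$ has a
section. The semiuniversal family is the pull-back of ours by this section.

Finally, the ideal $\RR\cap h\Lambda[t]$ defines a section of $\spec\RR\to T$
through the point $0\in Y_S$. Let $\mathfrak m$ be the corresponding maximal
ideal in a fiber. The natural map
$\mathfrak m/\mathfrak m^2\to h\CC[t]/h^2\CC[t]$ has the $|A|$ linearly
independent elements $hv_i$ in its image. This proves the last assertion.
\end{proof}

\begin{rmk}
\label{limits}
Suppose that $S=S_2(A)$ and $m-1\in A$. For any $i\in A$, the function which is
$1$ at $m+i$ and $0$ elsewhere is then an $(i+1)$-cocycle. It deforms $t^{m+i}$
to $t^{m+i}+\eps t^{m-1}$, and for large $i$ it violates stiffness. These
semigroups have positive density. To prove $w_g/n_g\to0$ along our lines, one
would have to control such additional deformations beyond first order.
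\end{rmk}

\section{Counting stiff semigroups}

Fix $\ell\geq42$ and $m\geq1000\,\ell$. We choose a random set $A$ with
$\ell$-sharp ends as follows.
\begin{itemize}
\item[i)] If $q=2$, each position in $[\ell,m-\ell)$ belongs to $A$ independently
with probability $p$, where $p$ is a fixed real number with $1/3\leq p\leq2/3$.
\item[ii)] If $q=3$, then $m$ is even, and $A$ is uniformly distributed among the
self-dual sets with $\ell$-sharp ends.
\end{itemize}
Each of the conditions (1)--(7) is a conjunction of instances, one for each value
of its parameters. The \emph{scale} of an instance is $\kappa=d+1$ for (1) and
(2), and $\kappa=\min\{k,m\}$ for (3)--(7). Instances of scale at most $\ell$
hold because the ends are sharp. Let $E_\kappa$ be the event that some instance
of scale $\kappa$ fails. The following estimate is proved in Appendix \ref{app}.

\begin{lemma}
\label{prob}
There exist absolute constants $C,a>0$ such that
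$\Pr(E_\kappa)\leq C\kappa^4e^{-a\kappa}$ for all $\ell<\kappa\leq m$.
\end{lemma}

From now on we fix $\ell\geq42$ so large that
\begin{equation}
\label{tail}
\sum_{\kappa>\ell}C\kappa^4e^{-a\kappa}<\frac14.
\end{equation}

Let $\varphi=(1+\sqrt5)/2$. We use the theorem of Zhai \cite{zhai} that
$n_g/\varphi^g$ converges to a finite positive limit. We also use the encoding of
the semigroups $S_2(A)$ by words in the letters $1$ and $2$, which underlies
Zhao's Fibonacci count of them \cite{zhao}.

\begin{proof}[Proof of Theorem \ref{thmA}]
Assign to each position $i\in[1,m)$ the letter $1$ if $i\in A$, and the letter
$2$ if $i\in B$. The sum of the letters is the genus $g$ of $S_2(A)$. In
particular $g/2<m\leq g+1$, so that $m\geq1000\,\ell$ for large $g$.

The set $A$ has $\ell$-sharp ends exactly when its word begins with $\ell-1$ ones
and ends with $\ell$ twos. Deleting these letters, we obtain a bijection between
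the semigroups $S_2(A)$ of genus $g$ with $\ell$-sharp ends, with $m$ arbitrary,
and the words with sum $G=g-3\ell+1$. The number $F_G$ of such words satisfies
$$
\varphi^{G-1}\leq F_G\leq\varphi^G.
$$
We take $p=\varphi^{-1}$, so that $1-p=\varphi^{-2}$. Then prescribed letters
with sum $W$ occur in prescribed positions with probability $\varphi^{-W}$.

We estimate the number of words with sum $G$ for which $E_\kappa$ occurs. Suppose
first that $\ell<\kappa\leq g/8$, and so $\kappa<m/4$. Then $E_\kappa$ depends
only on the first $\kappa-\ell$ and the last $\kappa-\ell$ letters of the
shortened word, and it does so in a way which is independent of $m$. A choice of
these letters with sum $W$ has $F_{G-W}\leq\varphi^G\varphi^{-W}$ completions.
Summing over the choices for which $E_\kappa$ occurs, we find at most
$\varphi^GC\kappa^4e^{-a\kappa}$ words.

Suppose next that $\kappa>g/8$. Every word with sum $G$ has probability
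$\varphi^{-G}$ in the model with its own value of $m$. Summing the bound of Lemma
\ref{prob} over $g/8<\kappa\leq m\leq g+1$, we find
$O(\varphi^Gg^6e^{-ag/8})$ words in total.

By (\ref{tail}), the number of words for which (1)--(7) hold is at least
$$
\varphi^G\left(\varphi^{-1}-\tfrac14-o(1)\right)\geq\tfrac13\,\varphi^{\,g-3\ell+1}
$$
for large $g$. The corresponding semigroups are stiff by Proposition \ref{stiff},
and they have the required property by Theorem \ref{versal}. Since $\ell$ is
fixed, Zhai's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The monomial curves in Theorem \ref{thmA} are not smoothable. By Proposition
\ref{sweep}, $w_g\leq(1-c)n_g$ for all large $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $m=2g/3$. There are $2^{m/2-\ell}=2^{g/3-\ell}$ self-dual sets $A$ with
$\ell$-sharp ends. By Lemma \ref{prob} and (\ref{tail}), at least three quarters
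of them satisfy (1)--(7). We apply Proposition \ref{stiff} and Theorem
\ref{versal} to the symmetric semigroups $S_3(A)$.
\end{proof}

\appendix

\section{Random patterns}
\label{app}

This appendix contains the elementary estimate used in the previous section.

\begin{proof}[Proof of Lemma \ref{prob}]
We begin with two reductions. By (\ref{depth}), an instance of (6) with
$k-1-i\leq m/4$ follows from (2). Since the lemma is used only to bound the
probability that (1)--(7) fail, we omit these instances from $E_m$. An instance
of (7) with $k-1\leq5m/4$ always holds, with $s=k-1$.

For $k\geq4m$ we have $A_k=A$, and $\Gamma_k$ contains every $s\in[0,5m/4]$ with
$2m+s\in S$. The sufficient conditions listed below are then independent of $k$,
so we may assume that $k\leq4m$. We allow $i,j,i',j'$ in (3) to be arbitrary
integers in $[0,2\kappa/3]\setminus\{k-m\}$ with $i-j=i'-j'\geq0$. Likewise, we
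allow $i$ in (6) to be any integer in $(2m/3,m)\setminus\{k-m\}$ with
$k-1-i>m/4$. This gives a list of $O(\kappa^4)$ instances of scale $\kappa$ which
does not depend on $A$. It suffices to show that each of them fails with
probability $O(e^{-a\kappa})$.

Let $\widetilde B$ be the union of $B$ and the negative integers other than $-m$.
For $0\leq s<k$ with $2m+s\in S$, we have $s\in\Gamma_k$ if and only if
$s+m-k\in\widetilde B$. Thus an instance holds as soon as one candidate in the
following table meets the demands in its row.
$$
\begin{array}{c|l|l|l}
 & \text{candidates} & \text{positions in }A & \text{positions in }\widetilde B\\
\hline
(1) & i\in[0,d/2] & i,\ d-i & \\
(2) & u\in[0,d] & u & m-1-d+u\\
(3) & s\in[2\kappa/3,\kappa) & s-i,\ s-i' & s+m-k,\ s-i+j+m-k\\
(4) & i\in[0,\kappa/7] & i,\ i+\delta,\ i+\delta+1 & \\
(5) & j\in[s-2\kappa/3,s/2] & j,\ s-j & \\
(6) & u\in[0,m/4] & u & i+u+m-k\\
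(7) & s\in[m,5m/4] & & s+m-k
\end{array}
$$
In rows (4) and (5) the positions lie in $[0,2\kappa/3]$, and we also require
them to differ from $k-m$. In every row there are at least $\kappa/24-1$
candidates. The positions demanded in $A$ lie in $[0,\kappa)$. Those demanded in
$\widetilde B$ are less than $m$, and if $\kappa<m$ they are at least $m-\kappa$.

We discard the candidates whose demands cannot be met. This can happen for four
reasons.

First, a position may equal $-m$, or it may equal $k-m$ in row (4) or (5). This
excludes a bounded number of candidates.

Second, a demand may contradict the sharp ends. This requires $\kappa>m-\ell$,
and then it excludes at most $4\ell\leq4\kappa/999$ candidates.

Third, the same position might be demanded in both $A$ and $\widetilde B$. In row
(2) this would force $d=m-1$. In row (3) it would force one of $i,j,i',j'$ to
equal $k-m$, and in row (6) it would force $i=k-m$. None of these cases occurs.

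Fourth, if $q=3$, two positions with sum $m-1$ might be demanded in the same set.
In rows (1) and (5) the two positions have sum $d$ or $s$, which differs from
$m-1$ because $3m-1\notin S$. In the other rows all positions increase with the
candidate, so only a bounded number of candidates are excluded.

At least $\kappa/30-O(1)$ candidates remain. Call a \emph{site} a position in
$[0,m)$ if $q=2$, and a pair $\{i,m-1-i\}$ if $q=3$. Distinct sites are
independent. Each remaining candidate involves at most four sites, and it meets
its demands with probability at least $3^{-4}$. Each site is involved in at most
eight candidates. We can therefore select at least $1/32$ of the remaining
candidates so that no two of them share a site. The probability that all the
selected candidates fail is at most
$$
(1-3^{-4})^{\kappa/960-O(1)},
$$
where the implied constant is absolute. This proves the lemma.
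\end{proof}

\end{document}
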